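\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathsf 1}
\newcommand{\sh}{\mathsf S}
\newcommand{\MM}{\mathbb M}

\title{On the robustness of intermingled basins in dimensions two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Intermingled basins persist under perturbation on manifolds with boundary, and they are known to be fragile among partially hyperbolic diffeomorphisms of the 3-torus. We show that in general they can be robust without any boundary. Every closed manifold of dimension at least three, and every closed non-orientable surface, carries a $C^r$-open set of diffeomorphisms, $r$ large, all of which have any prescribed number of ergodic physical measures with intermingled basins. The proof rests on a planar map that reproduces itself at smaller and smaller scales and cancels the effect of any small perturbation as it does so.
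\end{abstract}

\maketitle

\section{Introduction}

The basin of a physical measure consists of the initial conditions whose orbits have that measure as their statistics. For a uniformly hyperbolic diffeomorphism the basins are open up to sets of zero volume. An approximate knowledge of the initial condition then almost always determines the outcome.

Kan \cite{Kan} showed that the opposite may happen: two basins can both have positive volume in every open set (see also \cite{AYYK}). His examples persist under perturbation \cite{Kan,IKS}. However, their attractors lie in the boundary of the manifold, and every perturbation has to preserve that boundary.

There are also examples on closed manifolds \cite{Fa,MW,BP}; see \cite{FHS} for recent work. Ures and V\'asquez \cite{UV} asked whether the phenomenon can be robust there. They proved that, among dynamically coherent partially hyperbolic diffeomorphisms of $\mathbb T^3$, those having hyperbolic physical measures with intermingled basins form a set with empty interior (see also \cite{DVY}). We know of no published open set of examples on any closed manifold. Here we show that such sets exist on $\mathbb T^3$ itself, and even on surfaces.

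We say that distinct measures $\mu_1,\dots,\mu_k$ have \emph{intermingled basins} if there is a nonempty open set $U$ such that every nonempty open subset of $U$ meets each of the $k$ basins in a set of positive volume.

\begin{maintheorem}\label{A}
For every $k\ge2$ there is an integer $r$ with the following property. Let $M$ be a closed manifold of dimension at least three, or a closed non-orientable surface. Then there is a nonempty open set $\mathcal U\subset\mathrm{Diff}^r(M)$ such that every $f\in\mathcal U$ has $k$ ergodic physical measures with intermingled basins.
\end{maintheorem}

The set $\mathcal U$ contains $C^\infty$ maps, so the same holds in every higher regularity. A simpler use of the same construction gives robust non-convergence of averages.

\begin{maintheorem}\label{B}
On the same manifolds, for $r$ large, there is a nonempty open set of $C^r$ diffeomorphisms each of which has a nonempty open set of points whose empirical measures do not converge.
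\end{maintheorem}

This answers Takens' last problem \cite{Ta} with an open set of maps, where dense subsets of Newhouse domains were known \cite{CV,KS,BB}. It also shows that, in high regularity, systems whose physical measures describe almost every orbit are not dense, contrary to Palis' conjecture \cite{Pa}.

Let us say what is not proved. We do not claim that the measures in Theorem~\ref{A} are hyperbolic, or that their supports are disjoint; both conditions are imposed in \cite{UV}. Orientable surfaces are not covered, because Section~\ref{ss:wait} needs a map that fixes an arc pointwise and exchanges its sides. The integer $r$ is large and we do not estimate it.

Independent noise destroys both phenomena \cite{Ar}, so a proof must use the fact that a perturbed map makes the \emph{same} error each time an orbit returns to the same place. We build a planar map that simulates a smaller copy of itself and cancels these repeated errors to first order. The errors of successive copies then decrease superexponentially. Deep in the hierarchy we can therefore follow a very degenerate model with intermingled basins, whatever the perturbation was.

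Several ideas come from elsewhere. Reliability through self-simulation is due to G\'acs \cite{Ga}; see also \cite{DRS}. Cancelling systematic errors by conjugation is the principle of dynamically corrected gates \cite{KLV}. Planar maps that compute go back to Moore \cite{Mo}, and the realization of prescribed maps by renormalized iterates to Turaev \cite{Tu}. Our model is a non-autonomous form of crisis-induced intermittency \cite{GORY}, and the convergence is that of Newton's method.

Section~\ref{s:pre} fixes the language, and Section~\ref{s:ex} contains a toy cancellation and the Kan-like model. Errors are corrected in Section~\ref{s:cor} and the self-simulating map is built in Section~\ref{s:mach}. The theorems are proved in Section~\ref{s:proof}.

\section{Preliminaries}\label{s:pre}

\subsection{Physical measures}
The \emph{basin} of an invariant probability measure $\mu$ is the set of points $x$ whose empirical measures $\frac1m\sum_{i<m}\delta_{f^i(x)}$ converge to $\mu$. The measure is \emph{physical} if its basin has positive volume.

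\subsection{Orders of magnitude}
Fix $k$. Section~\ref{ss:kan} provides intervals $X\subset X'$ and rational polynomials $F,G$ that depend only on $k$. The letter $C$ denotes exponents that depend \emph{only on $k$}. Its value is increased finitely many times, and $r$ is large compared with the final value.

After $r$ we choose, in this order, an integer $D$, an integer $p_0\ge D$, a highly divisible integer $n$, finitely many words, and a small $\e>0$. Put
\[
R=\Z[1/n],\qquad t=\e^p,\qquad p\in\{2p_0,3p_0\}.
\]
Apart from powers of $n$, the denominators that we meet are bounded in terms of $k,r,p_0$, and we take them to be units of $R$. Constants in $O(\cdot)$ may depend on all the choices that precede $\e$.

A function of $(\e,z)$ is \emph{regular} if, on each bounded set of $z$, it is analytic for small $|\e|$, with Taylor coefficients in $\e$ that are polynomials in $z$. It is \emph{moderate} if it is $t^{-C}$ times a regular function. It is \emph{negligible} if it is $t^{r-C}$ times a regular function.

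We use the following fact twice.
\begin{itemize}
\item[$(*)$] Let $S$ be a nonempty subsemigroup of an abelian group of finite rank. If no nonzero homomorphism from the group to $\mathbb R$ is nonnegative on $S$, then $S$ is a subgroup.
\end{itemize}
Indeed, $S$ generates the whole rational vector space as a cone. So for $x\in S$ there are $m\ge1$ and $s\in S$ with $mx+s=0$, and $-x=(m-1)x+s\in S$.

\subsection{Letters}
Our maps are assembled from a fixed list of planar maps, called \emph{letters}. Each letter is defined on a union of discs, its \emph{cells}. The letters depend on three scales $\sigma,\varrho,\ell$, which are powers of $\e$ between $t^{900}$ and $t^{30}$. We put $\nu=t^2\sigma$ and $\psi(y)=y+y^2$.

\emph{Global letters.} These have one cell, of radius $t^{-2}$ and centered at the origin. They are the identity $\one$, the following maps, and their inverses:
\begin{gather*}
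T(x,y)=(x,y+1),\qquad E(x,y)=(x+y,y),\qquad E'(x,y)=(x,y+x),\\
N(x,y)=(x,y+\nu y^2),\qquad Z_\tau(x,y)=(x,\tau y),\quad \tau\in\{-1,2,n,\e\}.
\end{gather*}

\emph{Table letters.} These have cells of radius $\sigma$ centered at the points $(q,0)$, $0\le q<2^h$; we call them cell $q$. The \emph{tables} are three permutations $\pi_1,\pi_2,\pi_3$ of these integers that fix $0$, and two functions $\chi_1,\chi_2$ with values in $\{0,1\}$ that vanish at $0$. There are also parameters $c=(c_q)$. Their value is $c_q=q$, but we shall differentiate with respect to them. On cell $q$ write $\hat x=x-c_q$. The table letters are the following maps and their inverses:
\[
B(x,y)=(x,y+\hat x),\qquad P_\pi(x,y)=(c_{\pi(q)}+\hat x,y),\qquad
K_{\chi,g}(x,y)=(c_q+g^{\chi(q)}(\hat x),y).
\]
Here $\pi$ and $\chi$ are tables, $g$ is $\psi$ or multiplication by one of $-1,2,n,\e$, and $g^0=\id$.

\emph{The waiting letter.} The letter $\Omega$ is the identity map. Its cells have radius $\varrho$. One of them, cell $0$, is centered at the origin. The others, the \emph{segment cells}, overlap and are centered at the points $(1+\ell u,0)$, $u\in X'$. All estimates are uniform in $u$.

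On each cell, the \emph{normalized coordinate} $\zeta$ identifies the cell with the unit disc. The \emph{working coordinate} is $z=\zeta/t$.

\subsection{Words}
A \emph{word} is a finite sequence of letters, \emph{read from left to right in the order in which they act}. We write $|w|$ for its length and $w^{-1}$ for the reversed word of inverse letters. A \emph{loop} is a word that equals the identity map for all values of $\e$ and $c$.

Suppose that the initial point is a function of a variable $z$. A word is \emph{admissible} if each prefix, as a function of $z$, takes values in a cell of the next letter, is regular in the working coordinate of that cell, and has moderate inverse derivative. Concatenating admissible loops does not increase the exponent $C$, however many of them there are.

We record some standard words.
\begin{enumerate}
\item The letters $E,E',Z_n$ generate $SL_2(R)$. Using the quarter turn we can dilate or flip either coordinate.
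\item Contracting $y$ by $\e^i$, applying $E$ and expanding back gives the shear $x\mapsto x+\e^iy$. Its commutator with $T$ is a translation by $\e^i$.
\item The word $Q=NEN^{-1}E^{-1}$ is the shear $x\mapsto x+\nu y^2$. Contracting $x$ or $y$ beforehand changes its coefficient.
\item Conjugating the shear by $y^d$ with $N$ gives the shear by $(y+\nu y^2)^d$. An integer combination of its conjugates by powers of $Z_2$ isolates the term in $y^{d+1}$. Thus the shears by $F$ and $G$ are words, with an exponent $C$ that depends only on their degrees.
\item All global letters except $E'^{\pm1}$ commute with horizontal translations, and $B$ is $E'$ written in the coordinates $(\hat x,y)$. Replacing $E'$ by $B$ gives the \emph{local version} of each of these words, acting around $(c_q,0)$.
\item Let $a$ be a local shear or translation along one coordinate. Take the commutator of $a^{1/2}$ with the flip of that coordinate obtained from $K_{\chi,-1}$. The result equals $a$ where $\chi=1$ and the identity where $\chi=0$.
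\end{enumerate}

\subsection{Errors}
A perturbation of a letter $a$ is written $a\circ(\id+e)$, and the vector field $e$ is its \emph{error}. Suppose that $a$ has error $e_a(j)$ when it is applied at time $j$. To first order, the word $w=a_0\cdots a_{m-1}$ started at time $j$ has error
\begin{equation}\label{eq:err}
e_w(j)=\sum_{i<m}\varphi_i^*\,e_{a_i}(j+i),
\end{equation}
where $\varphi_i$ is the prefix of length $i$ and $\varphi^*Y=(D\varphi)^{-1}Y\circ\varphi$. We denote by $\sh$ the shift $j\mapsto j+1$.

Two kinds of errors are harmless. The first are the \emph{coboundaries} $Y_s-a^*Y_{s'}$, produced by changing coordinates by moderate polynomial fields before and after each step $s\to s'$. The second are the \emph{variations} $\dot a=(Da)^{-1}(\dot\e\,\partial_\e a+\dot c\cdot\partial_ca)$ of the parameters, with $\dot\e,\dot c$ moderate. Sums of these are called \emph{trivial}.

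\section{Examples}\label{s:ex}

\subsection{A toy example}
On the line, an error $e(y)\partial_y$ incurred once directly and once between two flips loses its even part. No combination of affine conjugations removes the error $y\partial_y$. But the pullback of $y\partial_y$ by $v+\kappa\psi(y)$ has derivative $1-2v/\kappa$ at the origin, and this can have either sign. So one nonlinear map is enough to cancel everything.

\begin{lemma}\label{l:toy}
For every $D$ there are germs $\beta_1,\dots,\beta_m$, $m\ge1$, of the form $v+\kappa\psi(ay)$, with $v\in\Z$, $\kappa\in\pm2^{\Z}$ and $a\in2^{\Z}$, such that $\sum_i\beta_i^*Y=O(y^D)$ for every polynomial field $Y$ of degree at most $D$.
\end{lemma}

\begin{proof}
The operators $\beta^*$, from polynomials to jets, are rational points of a finite-dimensional space. Let $\Lambda$ be a linear form that is nonnegative on all of them. As $\kappa\to0$ with either sign, $\kappa\beta^*$ tends to the operator
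\[
Y\mapsto \frac{Y(v)}{a(1+2ay)}\,\partial_y .
\]
Hence $\Lambda$ vanishes on these limits. By Vandermonde's determinant in $v$ and in $a$, they span the space, so $\Lambda=0$. Now apply $(*)$.
\end{proof}

\subsection{A Kan-like example}\label{ss:kan}
Let $X=[0,2k-1]$, $X'=[-1,2k]$ and $I_j=[2j-2,2j-1]$ for $1\le j\le k$. The unit intervals between the $I_j$ are the \emph{gaps}. Let $I_j'$ be the closed $\frac14$-neighbourhood of $I_j$. Fix a rational polynomial $G$ with
\[
G(X')\subset X,\qquad G(I'_j)\subset I_j,\qquad |G'|\le\tfrac14\ \text{ on }I_j'.
\]

\begin{lemma}\label{l:F}
There is a rational polynomial $F$ with $F(X)=X$ and the following properties.
\begin{enumerate}
\item The integers of $X$ are fixed, with multiplier larger than $4$, and the critical points in $X$ are nondegenerate. Also $F(I_j)=I_j$, and both endpoints of $I_j$ are images of interior critical points of $I_j$.
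\item Every interval $J\subset X$ has an iterate of order $O(1+|\log|J||)$ that contains some $I_j$.
\item Every neighbourhood of an endpoint of a gap has an iterate equal to $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a large odd $m$. On each $I_j$ let $F$ be the Chebyshev polynomial of degree $m$, rescaled to $I_j$. Extend it smoothly over the gaps in the form $(k-\frac12)(1-\cos\theta(x))$, with $\theta'$ comparable to $m^2$.

Let $\rho(x)=\mathrm{dist}(x,\Z)^{-1/2}$. Within $m^{-3}$ of $I_j$, the ratio $\rho(F)|F'|/\rho$ is at least of order $m$. Elsewhere $\rho(F)|F'|$ is at least of order $m^2$, while $\rho\le m^{3/2}$. So $\rho(F)|F'|\ge5\rho$ for $m$ large.

With $4$ in place of $5$, this inequality survives $C^2$-small perturbations that keep the values at the integers and the critical values. We first move the critical points to rational positions. We then approximate by a rational polynomial satisfying these finitely many rational linear conditions. Property (1) holds.

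An interval containing at most one critical point has its $\rho$-length at least doubled by $F$. The image of an interval containing two critical points contains some $I_j$. This gives (2).

Finally, the iterates of a half-neighbourhood inside a gap grow until they contain a critical point of that gap. The next iterate contains the gap, and the one after is $X$.
\end{proof}

On the rectangle $\Pi=X\times X'$ consider the embeddings
\begin{equation}\label{eq:henon}
f_t(u,v)=\bigl((1-t)F(u)+\tfrac32t+t^2v,\ u\bigr).
\end{equation}
The drift towards $\frac32$ makes each $I_j$ leak slightly into a gap.

\begin{prop}\label{p:kan}
There is $\gamma>1$ with the following property. Let $t_0$ be small and $t_{i+1}\le t_i^\gamma$, and let $g_i$ be an embedding of $\Pi$ that is $t_i^3$-close to $f_{t_i}$ in $C^1$. Then $g_i(\Pi)\subset\Pi$. Let $u_i$ be the first coordinate of $g_{i-1}\circ\dots\circ g_0$. Then, for each $j$, the set of points with $u_i\in I_j$ for all large $i$ has positive area in every nonempty open subset of $\Pi$.
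\end{prop}

\begin{proof}
We have $u_{i+1}=F(u_i)+t_i(\frac32-F(u_i))+O(t_i^2)$, which gives the invariance of $\Pi$. The Jacobian of $g_{i-1}\circ\dots\circ g_0$ is at least $\prod_{l<i}t_l^3\ge t_i^\delta$ in absolute value, where $\delta=3/(\gamma-1)$.

If $u_i\in I_j$ and $u_{i+1}\notin I_j$, then $u_i$ is within $O(\sqrt{t_i})$ of a fixed finite set. So, for $\gamma$ large,
\begin{equation}\label{eq:leak}
\mathrm{area}\{u_i\in I_j,\ u_{i+1}\notin I_j\}=O(t_i^{1/2-\delta})\le t_i^{1/4}.
\end{equation}

Let $V\subset\Pi$ be a disc. By the Jacobian bound, the interval $V_i=u_i(V)$ has length at least $t_i^{2\delta}$ for large $i$. By Lemma~\ref{l:F}(2), $F^m(V_i)$ contains some $I_{j_0}$, with $m=O(1+\delta|\log t_i|)$. For $\gamma$ large, $u_{i+m}$ is within $t_i^{1/2}$ of $F^m(u_i)$. Hence $V_{i+m}$ contains all the critical points of $I_{j_0}$.

Let $b$ be the endpoint of $I_{j_0}$ that faces $\frac32$. The next interval contains the midpoint of $I_{j_0}$ and a point strictly beyond $b$, in the gap. While that point stays near $b$, its distance to $b$ at least doubles at each step, since the drift pushes it the same way. So some later $V_{i'}$ contains a neighbourhood of $b$ of fixed size. By Lemma~\ref{l:F}(3), there are then arbitrarily large $l$ such that $V_l$ contains the midpoint of every $I_j$.

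The function $u_l$ has Lipschitz constant at most $A^l$ for a fixed $A$. Thus $\{u_l\in I_j\}\cap V$ has area at least a constant times $A^{-2l}$. For large $l$ this exceeds $\sum_{i\ge l}t_i^{1/4}$, and \eqref{eq:leak} finishes the proof.
\end{proof}

\section{Correction of errors}\label{s:cor}

In this section the scales are fixed. A family $e=(e_a(j))$ is \emph{slowly varying} if, on each cell, $e_a(j)$ is a moderate function of $(tj,\zeta)$. No relation between different letters or cells is required. The family is \emph{uniform} if all the $e_a(j)$ are restrictions of one such field on the global cell.

Modulo negligible terms, such errors are polynomials of degree at most $r$ in $(j,z)$. We replace them by these polynomials. Equalities between errors are understood modulo negligible terms.

\begin{prop}\label{p:cor}
Every slowly varying family can be written, linearly in $e$, as
\begin{equation}\label{eq:dec}
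e_a(j)=e'_a(j)+Y(j)-a^*Y(j+1)+\dot a .
\end{equation}
Here $Y$ is a moderate polynomial in $(j,z)$, the variation $\dot a$ does not depend on $j$, and the following holds. For each letter $a$ and each starting time there is a word $\hat a$ such that:
\begin{enumerate}
\item $\hat a$ equals $a$ as a map for all $\e$ and $c$, and it is admissible whenever $a$ is applied admissibly;
\item $\hat a$ has zero error for the family $e'$;
\item $\hat a$ depends neither on $e$, nor on the tables, nor on their size $2^h$;
\item if $a$ is global or $a=\Omega$, then $\hat a$ contains no table letter. Otherwise it applies table letters only on the cells where $a$ starts and ends, and it uses no table other than the one in $a$.
\end{enumerate}
For uniform families there are words with the same properties and $e'=e$.
\end{prop}

\subsection{Tests}
We work in two \emph{regimes}. In the global regime, $z$ is the working coordinate of the global cell and only global letters are used. In the local regime, $z$ is the working coordinate of an unspecified table cell $q$.

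Consider a word whose prefixes are compositions of moderate affine maps with a bounded number of maps $(x,y+\delta y^2)$, $\delta=O(t)$, and of their inverses. Its error has degree at most $D$ in $(j,z)$, where $D$ depends only on $r$. This fixes $D$. Since $p\ge D$, the operators $(Z_\e^{\pm1})^*$ have moderate coefficients in these degrees.

A \emph{test} is a pair of admissible loops $w,w'$ of equal length whose errors have degree at most $D$. A polynomial in $j$ is \emph{known} if it is a combination of time shifts of coefficients of differences $e_w-e_{w'}$ over tests. The coefficients of the combination must be moderate elements of $R[\e^{\pm1}]$. The tests and the combination must be the same for all the families, cells and tables under consideration. Values of known polynomials at integer times are also called known, and so are fields with known coefficients.

The next lemma says that whatever can be measured can be cancelled.

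\begin{lemma}\label{l:main}
In either regime, suppose that the polynomial $e_\one(j)$ is known. Then every known field of degree at most $D$ is the error of an admissible loop, started at any prescribed time. It is also an integer combination of time shifts of differences $e_w-e_{w'}$, where $w,w'$ are admissible loops of equal length.
\end{lemma}

\begin{proof}
Put $\omega=t\sigma=\e^{p_1}$, so that $p_1\ge D$. In the working coordinate of either regime we have admissible words for the unit translations, for the elementary matrices with entry $\pm1/n$, for the doubling $\Delta$, and for
\[
\mathsf N=(x,y+\omega y^2),\qquad \mathsf Q=(x+\e y^2,y),\qquad \mathsf Z=\omega^2\,\id .
\]
Globally, $\mathsf N=N$. Locally, we expand $y$ by $1/\nu$, apply $N$ and contract back. The word $\mathsf Q$ is $\mathsf NE\mathsf N^{-1}E^{-1}$ conjugated by a contraction of $x$. Call these words \emph{generators}. Let $\mathbb G$ be the set of words in the translations, the elementary matrices, $\mathsf N$, $\mathsf Q$ and their inverses.

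For a loop $w$ put $X_w=e_w-e_{\one^{|w|}}$. By \eqref{eq:err},
\begin{equation}\label{eq:conj}
e_{awa^{-1}}=e_{a\one^{|w|}a^{-1}}+\sh^{|a|}a^*X_w .
\end{equation}
Coefficients of a polynomial are $R$-combinations of its values at integer points. Conjugating a test by a contraction and a translation multiplies such a value by any desired moderate power of $\e^{-1}$. So there is a finite set $\mathcal W$ of admissible loops with the following property. The $R[\e,\sh^{\pm1}]$-module $\mathcal K$ generated by the coefficients of the $X_w$, $w\in\mathcal W$, contains the coefficients of $e_\one$ and of the given field. Prescribing the starting time amounts to shifting that field.

We add to $\mathcal W$ the loops $a\one^la^{-1}$ for $l\le D+1$, where $a$ is a generator or the inverse of a generator other than $\mathsf Z$. Their errors are polynomial in $l$, so they have coefficients in $\mathcal K$ for every $l$. We also add the words $\one^{|w|}$, $w\in\mathcal W$.

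\smallskip
\emph{Step 1: a module of fields.} Let $\mathfrak e_i$ be the module of polynomial fields over $R$ of degree at most $i$ whose divergence has degree at most $i-p_1$. (The divergence is zero if $i<p_1$.) Put
\[
\mathcal E=\omega^{-2}\sum_{i\ge0}\e^i\mathfrak e_i ,
\]
truncated at an order beyond which products with $\mathcal K$ are negligible. This is an $R[\e]$-module containing all fields over $R$ of degree at most $D$. It is invariant under $\mathbb G$ and $\Delta^{\pm1}$: each power of $\e$ in $\mathsf Q^*$, and each power of $\omega$ in $\mathsf N^*$, raises degrees by at most one, and $\mathsf Q$ preserves area.

We claim that $\mathcal E$ is generated, as a group, by the fields $\omega^{-2}g^*v$ with $g\in\mathbb G$ and $v\in R^2$. Let $\mathfrak e_i'\subset\mathfrak e_i$ be the module of leading coefficients of order $i$ in the subgroup they generate. It is invariant under integer affine maps of determinant one, and $\mathfrak e_0'=R^2$. Applying $\mathsf Q^*-1$ and $\mathsf N^*-1$ gives
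\[
[y^2\partial_x,\mathfrak e'_i]\subset\mathfrak e'_{i+1},\qquad [y^2\partial_y,\mathfrak e'_i]\subset\mathfrak e'_{i+p_1}.
\]
The first bracket takes the Hamiltonian $xy^i$ to a nonzero multiple of $y^{i+2}$. The affine images of $y^{i+2}$ span all polynomials of degree at most $i+2$. By induction, $\mathfrak e'_i$ contains all divergence-free fields of degree at most $i$. The second bracket takes $x^{i-p_1}\partial_y$ to a field with divergence $\pm2x^{i-p_1}$, whose affine images give all the allowed divergences. So $\mathfrak e_i'=\mathfrak e_i$, and the claim follows.

Let $\MM=\mathcal E\cdot\mathcal K$, modulo negligible fields. It is a finitely generated $R$-module, and $(\sh-1)^{D+1}\MM=0$. We shall realize every element of $\MM$.

\smallskip
\emph{Step 2: amplifiers.} Let $g\in\mathbb G$, $m\ge0$ and $w\in\mathcal W$, and let $T_v$ be the translation by $v\in\Z^2$. Put
\[
A(g,m,v,w)=(g\,\Delta^{-m}\,\mathsf Z\,T_v)\ w\ (g\,\Delta^{-m}\,\mathsf Z\,T_v)^{-1}.
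\]
Let $\mathcal S$ be the set of nonempty concatenations of these loops and of $\one$. They are all admissible, with one exponent $C$. By \eqref{eq:conj} and Step 1, their errors lie in $\MM$.

Replacing $w$ by $\one^{|w|}$ changes the error of $A(g,m,v,w)$ by a time shift of
\begin{equation}\label{eq:amp}
g^*\sum_{d=0}^D(2^{-m}\omega^2)^{d-1}X_{w,d},
\end{equation}
where $X_{w,d}$ is the part of degree $d$ of $X_w(v+\cdot)$. An integer combination over $m$ isolates the term $\omega^{-2}g^*X_w(v)$, multiplied by a unit of $R$.

We may follow $g$ by any element of $SL_2(R)$, and these matrices generate all $2\times2$ matrices over $R$ additively. By Step 1, the time shifts of the fields $\omega^{-2}g^*X_w(v)$ therefore generate $\MM$ as a group. So do the time shifts of the differences of errors of words of $\mathcal S$ of equal length. This proves the second assertion.

\smallskip
\emph{Step 3: no preferred sign.} Put $\MM_i=(\sh-1)^i\MM$. Let $S_i\subset\MM_i/\MM_{i+1}$ be the set of classes of those errors of words of $\mathcal S$ that lie in $\MM_i$. It is closed under addition.

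Let $\Lambda\colon\MM/\MM_1\to\mathbb R$ be a homomorphism that is nonnegative on $S_0$. Compare $A(g,m,v,w)$ with the amplifier in which $g$ is followed by $-\id$. Expand both errors by \eqref{eq:conj}. The only terms that grow faster than a polynomial in $m$ are the constant terms magnified by $\Delta^{-m}$, and they have opposite signs in the two loops. So the two values of $\Lambda$ have a polynomially bounded sum. Being nonnegative, each of them is polynomially bounded.

The same holds with $\one^{|w|}$ in place of $w$. By \eqref{eq:amp}, $2^m\Lambda(\omega^{-2}g^*X_w(v))$ is polynomially bounded in $m$, so it vanishes. Hence $\Lambda=0$, and $S_0$ is a group by $(*)$. By Step 2, $S_0=\MM/\MM_1$.

\smallskip
\emph{Step 4: dependence on time.} We prove by induction that $S_i=\MM_i/\MM_{i+1}$. Suppose this is true up to $i$. Given $\Theta\in\MM_i$, choose $w,\bar w\in\mathcal S$ whose errors are $\Theta$ and $-\Theta$ modulo $\MM_{i+1}$. Modulo $\MM_{i+2}$, the error of $w^m\bar w^m$ is
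\[
-\tfrac12(|w|+|\bar w|)\,m^2\,(\sh-1)\Theta
\]
plus $m$ times a fixed element of $\MM_{i+1}$. Since $\Theta$ is arbitrary, $(*)$ shows that $S_{i+1}$ is a group.

Let $\mathcal D_i$ be the set of differences $e_w-e_{w'}\in\MM_i$ with $w,w'\in\mathcal S$ of equal length. Consider a pair that defines an element of $\mathcal D_{i+1}$. By the induction hypothesis, a suffix brings the error of $w$ into $\MM_{i+1}$. The same suffix does so for $w'$. So the class of the difference belongs to $S_{i+1}$.

It remains to see that $\mathcal D_{i+1}$ generates $\MM_{i+1}/\MM_{i+2}$. The corresponding statement for $\mathcal D_0$ is Step 2. If $\Theta=e_w-e_{w'}\in\mathcal D_i$, the words $w\one^lw'$ and $w'\one^lw$ show that $(1-\sh^{|w|+l})\Theta\in\mathcal D_{i+1}$. For $l=0$ and $l=1$ these classes differ by $(\sh-1)\Theta$. This completes the induction.

Finally, any element of $\MM$ is realized by appending loops that correct the error modulo $\MM_1,\MM_2,\dots,\MM_{D+1}=0$.
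\end{proof}

\subsection{All errors are known}
Assume that $e_\one$ is known globally. We note three rules for the local regime.

\begin{itemize}
\item[(a)] If $\kappa$ is known globally, then $\kappa\,(tq)^i$ is known locally for $i\le D$. Indeed, it is the value at the center of cell $q$ of the known global field $\kappa z_1^i\partial_x$. By Lemma~\ref{l:main}, that field is a combination of differences of errors of global loops of equal length. These loops are local tests: a moderate global field has degree at most $r$ on the much smaller working disc of a table cell. Consequently, known errors of global letters are known wherever a local word uses them.
\item[(b)] If $\kappa$ is known locally, so is $\chi(q)\kappa$. Conjugating a test by $K_{\chi,-1}$ changes the sign of one component at the center exactly when $\chi(q)=1$, and translations and turns reduce to this case.
\item[(c)] What is known on cell $q$ is known on the cells $\pi^{\pm1}(q)$, by conjugating the tests with $P_\pi^{\mp1}$.
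\end{itemize}

\begin{lemma}\label{l:known}
For slowly varying families there is a decomposition \eqref{eq:dec} with $e'_\one=0$, in which $e'_a$ is known for every global or table letter $a$. For uniform families, $e_a$ itself is known.
\end{lemma}

\begin{proof}
For a uniform family, the words $a\one$ and $\one a$, each followed by $a^{-1}$, show that $(a^*-1)e_\one$ is known for $a=T,E,E'$. The same follows for products of these letters and their inverses. We use repeatedly the following principle:
\begin{quote}
if $(w^*-1)Y$ is known for a horizontal and a vertical translation $w$, then $Y$ is known up to its constant term.
\end{quote}
It holds because a difference operator with step $\delta$ is $\delta\partial$ times an operator invertible over $R[\delta]$. Taking $a=-\id$ then gives the constant term of $e_\one$. Rule (a) deals with the table letters.

Now let $e$ be slowly varying. Solve $Y(j)-Y(j+1)=e_\one(j)$ and subtract the corresponding terms in \eqref{eq:dec}. Then $\one$ has no error. This remains true after each of the time-independent subtractions below, and we keep the name $e$ for what is left.

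The loops $a\one^la^{-1}$ show that $e_a(j)+a^*e_{a^{-1}}(j+l+1)$ is known for all $j$ and $l$. So the dependence on time is known, and $e_{a^{-1}}$ is known as soon as $e_a$ is. We may therefore put $j=0$ everywhere.

Two admissible words that are equal as maps give a test, after padding with $\one$ and appending an inverse. Thus \emph{a relation $wa=aw'$, in which $w$ and $w'$ have known errors, shows that $(w^*-1)e_a$ is known}. Here $a$ may itself be a word.

\smallskip
\emph{Global letters.} Let $T'$ be a word in $T,E,E'$ for the horizontal unit translation, and let $\Delta$ be the doubling word. Subtract a coboundary so that $e_{T'}=0$, $e_T=0$ on the line $x=0$, and $e_\Delta(0)=0$. Since $T$ and $T'$ commute, $e_T$ is known.

If $a$ is linear with integer entries, the relations $T_va=aT_{a(v)}$ give $e_a$ up to a constant. So $e_\Delta$ is known, and $\Delta a=a\Delta$ gives the constant. This settles $E,E',Z_{-1},Z_2,Z_n$.

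The letters $Z_\e$ and $N$ commute with $T'$ and with the doubling of $x$. Up to known terms, their errors therefore have the form $b(y)\partial_y$. As $Z_\e$ also commutes with $Z_2$, its function $b$ is linear up to known terms. We remove it by a variation $\dot\e$, which does not affect the previous letters. Now $e_{Z_\e}$ is known.

The word $Q$ conjugates translations to affine maps with coefficients in $\Z[\nu]$, and it commutes with $\mathrm{diag}(4,2)$. So $e_Q$ is known. On the other hand, up to known terms, $e_Q=(1-W^*)e_N$, where $W$ is the shear $x\mapsto x+y+\nu y^2$. For $e_N=b(y)\partial_y$ this equals $(1+2\nu y)b(y)\partial_x$. Hence $e_N$ is known.

\smallskip
\emph{Table letters.} The unit translations of the local working coordinate are words in global letters, so their errors are known by (a). Their relations with $B$ give $e_B$ up to a constant vector $(v_1,v_2)$. The relation $BZ_2=Z_2BB$ gives $v_1$. We remove $v_2$ by a variation $\dot c_q$. Now all local versions of global words have known errors.

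The letter $P_\pi$ commutes with local translations and with the local doubling. By (c), its error is known.

Let $K=K_{\chi,g}$. It commutes with vertical translations and with $Z_2$. Using (b), its error is $b(\hat x)\partial_x$ up to known terms. If $g=-1$, then $K$ commutes with the doubling of $\hat x$, so $b=\alpha\hat x$ up to known terms. The relation $KK=\one$ then gives $2\alpha$.

For the other $g$, let $W$ be the shear that adds $g^{\chi(q)}(\hat x)=\hat x+\chi(q)(g(\hat x)-\hat x)$ to $y$. It is a word in $B$, $K_{\chi,-1}$ and global letters, and $WK=KB$. So $(W^*-1)e_K$ is known. Up to known terms this is $-b\,(g^{\chi(q)})'\partial_y$. The derivative has a moderate inverse, so $b$ is known.

Each of these finitely many deductions loses at most a factor $t^{-C}$.
\end{proof}

For a global or table letter $a$ applied at time $j$, let $\hat a$ be $a$ followed by a loop from Lemma~\ref{l:main} whose error is $-a_*e'_a(j)$. Properties (1)--(4) of Proposition~\ref{p:cor} follow from the construction. It remains to treat $\Omega$.

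\subsection{The waiting letter}\label{ss:wait}
The segment cells form a continuum, so we cannot use their centers. Instead we use the fact that $\Omega$ is itself a loop. Take $\beta_1,\dots,\beta_m$ from Lemma~\ref{l:toy}, with $D\ge r$, and put $\mu=t\varrho$. The maps
\[
b_i(x,y)=\bigl(x,\mu\beta_i(\nu y)\bigr),\qquad H(x,y)=(x+y,-x)
\]
are admissible global words. The $m^2$ maps $\varphi=b_i\circ H\circ b_{i'}$ move $x$ by $O(\mu)$ and bring $y$ to size $O(\mu)$. So they preserve the working disc of each cell of $\Omega$, up to a constant factor.

Let $Y$ be a moderate field of degree at most $D$ on one of these cells. By Lemma~\ref{l:toy}, $\sum_ib_i^*Y$ is horizontal, modulo negligible terms. Its pullback by $H$ is vertical, and for fixed $x$ it has degree at most $D$ in $y/\mu$. By Lemma~\ref{l:toy} again,
\begin{equation}\label{eq:null}
\sum_\varphi\varphi^*Y=0 .
\end{equation}

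Enumerate these maps as $\varphi_0,\dots,\varphi_{m_1-1}$, where $m_1=m^2$, and pad their words to a common length. Concatenate the loops $\varphi_{s(l)}\,\Omega\,\varphi_{s(l)}^{-1}$ for $0\le l<m_1^{D+1}$, where $s(l)$ is the sum of the digits of $l$ in base $m_1$, taken modulo $m_1$.

By Prouhet's theorem \cite{Wr}, a polynomial in $l$ of degree at most $D$ has the same sum over each class $\{s(l)=i\}$. So \eqref{eq:null} shows that the errors of $\Omega$ contribute nothing, even though they depend on time. The errors of the global letters contribute a known global field of degree at most $D$, and one last global loop cancels it. This defines $\hat\Omega$ and proves Proposition~\ref{p:cor}.

Note that every $\Omega$ in $\hat\Omega$ is applied at an abscissa within $O(t\varrho)$ of the initial one.

\section{A self-simulating machine}\label{s:mach}

A \emph{machine} consists of finitely many \emph{states}, each a copy of the disc of radius $t^{-3}$, and of \emph{steps}. A step maps some cells of one state into another state by a letter. In a \emph{perturbed machine}, each step $a$ is replaced by $a\circ(\id+e)$. We let $\|e\|$ be the largest $C^r$ norm of these errors in the normalized coordinates of the cells. A step $\Omega$ on a segment cell is called \emph{long}; all other steps are \emph{ordinary}.

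Fix an even $m_0$ with $2^{m_0/2}\ge2\gamma$. We build one machine for each \emph{type} $\alpha\in\Z/m_0$. For $\alpha$ even we take $t=\e^{2p_0}$, and the next type has parameter $\e'=\e$. For $\alpha$ odd we take $t=\e^{3p_0}$ and $\e'=\e^2$. The next value $t'$ of $t$ is then $t^{3/2}$ or $t^{4/3}$.

The machine of type $\alpha$ is \emph{level} $0$. For $0\le i\le4$, level $i$ executes a word $W_i$ that simulates one step of level $i+1$. Levels $1$ to $4$ are cycles of states, with one step for each letter of $W_i$. Level $5$ is the machine of type $\alpha+1$. The scales are
\[
\sigma_i=t^{30+2i},\qquad \varrho_i=t^{600+40i}\quad(0\le i\le4),\qquad
\ell_0=t^{50},\qquad \ell_1=\dots=\ell_5=(t')^{50}.
\]
At level $5$ we have $\sigma_5=(t')^{30}$ and $\varrho_5=(t')^{600}$. In all cases $\sigma_{i+1}\le t^2\sigma_i$ and $\varrho_{i+1}\le t^2\varrho_i$. Put $\lambda=t^{1000}$.

\subsection{The interpreter}\label{ss:int}
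Give all states, of all levels and types, distinct \emph{positions} $q\in[1,L]$. Positions are consecutive along each cycle of levels $1$ to $4$. Let $a_q$ be the letter applied at position $q$, and number the letters $1,\dots,b_0$. The tables are chosen as follows:
\begin{itemize}
\item $\pi_1$ sends each state to its successor;
\item $\pi_2(q)=q+L$ for $1\le q\le b_0L$;
\item $\chi_1(q+bL)=1$ exactly when $a_q$ is the $b$-th letter;
\item $\pi_3$ permutes the $h$ binary digits cyclically, and $\chi_2$ is the last digit.
\end{itemize}
Partial injections are extended to permutations arbitrarily.

A point $\xi$ of the state at position $q$ of level $i+1$ is encoded, in the first state of level $i$, as
\[
\Phi_q(\xi)=(c_q,0)+\lambda\xi .
\]
We construct a word $V_i$, independent of the tables, such that for all $\e$ and $c$
\begin{equation}\label{eq:sim}
V_i\circ\Phi_q=\Phi_{\pi_1(q)}\circ a_q
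\end{equation}
on the cells of $a_q$. It has one block for each letter $a$ of level $i+1$, followed by $P_{\pi_1}$. The block acts on $\xi$ as $a$ if $a_q=a$, and as the identity otherwise. Conjugating $K_{\chi_1,g}$ by $P_{\pi_2}^b$ gives an operation controlled by the condition that $a_q$ be the $b$-th letter.

\emph{Global letters.} We use controlled local words. The dilations $Z_\tau$ come from $K_{\chi_1,\tau}$ and a turn; the letter is applied twice for $\tau=\e^2$. The letter $N$ comes from $K_{\chi_1,\psi}$, after a dilation and a turn that make $\hat x$ equal to $\nu_{i+1}\xi_2$. The letters $T,E,E'$ come from commutators.

\emph{Table letters and $\Omega$.} First multiply $\xi_1$ by $\lambda$ unless $a_q=a$. A local quarter turn, followed by the opposite global one, moves the position from the $x$-axis to the $y$-axis and leaves $\xi$ unchanged. Two dilations then bring the point to
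\begin{equation}\label{eq:hid}
\bigl(\xi_1,\ \lambda(c_q+\lambda\xi_2)\bigr).
\end{equation}
The position is now \emph{hidden}. The point lies in the cell of $\xi$ if $a_q=a$, and in cell $0$ otherwise.

If $a$ is $P_\pi^{\pm1}$, $K_{\chi,g}^{\pm1}$ or $\Omega$, we apply $a$ (again twice for $g=\e^2$) and undo the preparation. This works because these letters leave $y$ alone and are the identity on cell $0$.

For $B$, we apply instead the local shear $y\mapsto y+\frac12\lambda^2\hat x$ and undo the preparation. We then take the commutator of this block with the controlled flip of $\xi_2$, which removes its effect when $a_q\ne B$. For $B^{-1}$ we change the sign.

Outside the hidden phases, table letters are applied on the cells $q+bL$, $0\le b\le b_0$. We call these uses \emph{exposed}.

By the choice of scales, $V_i$ is admissible in the normalized coordinate $\zeta$ of each cell of $a_q$. More precisely, fix the letter $a_q$ and its cell. Then every prefix before the final $P_{\pi_1}$ is a regular function of $(tq,\zeta)$. This holds in the working coordinate of the global cell and, at table letters and $\Omega$, in that of the cell in use.

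\subsection{The five routines}\label{ss:rout}
To obtain $W_1$ and $W_2$, replace the letters of $V_1$ and $V_2$, one after another, by the words $\hat a$ for slowly varying families. To obtain $W_3$, do the same in $V_3$ with the words for uniform families. The lengths of these three words do not depend on $h$.

\smallskip
\emph{The routine $W_0$.} It is $V_0$, uncorrected, with its single letter $\Omega$ replaced by two steps, a \emph{fork} and a \emph{join}. Both are the identity on table cells. On cell $0$ the fork leads directly to the join. On cell $1$, whose working disc contains the segment cells of level $1$, it leads to a \emph{detour}, and the detour leads to the join.

The detour applies the global word
\begin{equation}\label{eq:det}
(1+\ell_1u,\ y)\mapsto\bigl(1+\ell_0(G(u)+y),\ \lambda u\bigr),
\end{equation}
then $m_*$ long steps $\Omega$, and then the inverse of \eqref{eq:det}.

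The join consists of three states with a common successor. They accept cell $0$ from the fork, cell $1$ from the detour, and cell $2$ from the side chain defined below. Thus the machine is injective.

\smallskip
\emph{The routine $W_4$.} Its purpose is to remove the dependence on $c$. Let $\mu=t\sigma_4$. A global shear followed by a local one adds $\mu x-\mu\hat x=\mu c_q$ to $y$.

We can also subtract $\mu q$ from $y$, exactly and for all $c$. For each $l<h$, bring the $l$-th binary digit of $q$ to the last place with a power of $P_{\pi_3}$. Subtract $2^l\mu\chi_2$ by a controlled translation, and bring the digit back.

Conjugating the result by a contraction of $y$ and a local turn gives a word $\Theta$, of length $O(h^2)$, that acts on cell $q$ as $x\mapsto x+c_q-q$. For every table letter $a$, the word $\Theta a\Theta^{-1}$ is the letter $a$ with $c_q=q$ for all $q$. We make this replacement throughout $V_4$, and use $\Phi_q$ with $c_q=q$.

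Level $5$ has forks and joins, so we add two blocks of the hidden kind to $V_4$ and count them among the $b_0$ letters. In the coordinates \eqref{eq:hid}, they add or subtract $\lambda(x-\hat x)$ from $y$. They thus add or subtract the number of the cell of $\xi$ from the position. A fork is given two consecutive positions and a join three, all marked with the corresponding block. The preparation can then be undone at the new position, and $\pi_1$ leads to the right successor. This defines $W_4$, of length $O(h^2)$.

\smallskip
An ordinary step of level $5$ takes $|W_0|\cdots|W_4|$ ordinary steps of level $0$, where $|W_0|$ does not count the detour. Let $m_*$ be twice the largest of these products over all types. A long step of level $5$ contains at least $m_*$ long steps of level $0$. Their number and their states are the same for all long steps of level $5$.

\smallskip
\emph{The side chain.} Each machine has one more chain of states. It is preceded by a dummy state $s^\sharp$ carrying $\Omega$, on a disc of radius $\varrho$ centered at $(2,0)$. This dummy step serves only to define an unperturbed trajectory. The chain receives a point $(2,0)+\lambda(u,v)$, with $(u,v)$ near $\Pi$, and does the following.
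\begin{enumerate}
\item It recovers $(u,v)$. If $\alpha=0$, it replaces $(u,v)$ by $f_t(u,v)$, see \eqref{eq:henon}.
\item It moves the point to $(1+\ell_0u,\lambda v)$, makes one long step, and moves it back.
\item Consider the unperturbed execution of the level $5$ step $s^\sharp$ on the point $(2,0)+\lambda'(u,v)$, where $\lambda'=(t')^{1000}$. It passes the fork of level $0$ on cells $0$ and $2$ only; regard these passages as the identity. The side chain encodes the point, repeats the letters of this execution up to the \emph{last} passage on cell $2$, and enters the join.
\end{enumerate}
From then on, the cycle of level $0$ completes the execution. The point arrives at the beginning of the side chain of level $5$, and the process starts again.

The encoding in (3) needs integer translations of size at most $L$, which are words of length $O(h)$. We pad them so that all lengths are fixed before the positions. Altogether there are $O(h^2)$ states. So for $h$ large we can choose $L$ to accommodate them all, with $(b_0+1)L<2^h$. This fixes the tables and the machines, independently of $\e$.

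\subsection{First-order analysis}
Let $\mathcal L_i$ send errors of level $i$ to the errors that they induce on level $i+1$. It is the sum \eqref{eq:err} along $W_i$, pulled back by $\Phi_q$. Let $\mathcal T$ denote the trivial errors. On a cycle with steps $s=1,2,\dots$ and letters $a_s$, consider three more classes.
\begin{itemize}
\item[$\mathcal A$:] $e_s=e_{a_s}(s)$ for a slowly varying family, plus a moderate global field at the first step.
\item[$\mathcal H$:] $e_s=e_{a_s}(s)$ for a uniform family. Thus $\mathcal H\subset\mathcal A$.
\item[$\mathcal B$:] $e_s$ is moderate on each cell and depends arbitrarily on $s$. If $a_s$ is a table letter, $e_s$ depends on the cell $q$ only through $\chi(q)$ and, regularly, through $tq$ and $t\pi^{\pm1}(q)$. Here $\chi$ or $\pi$ is the table in $a_s$, and the sign is that of $a_s$.
\end{itemize}

\begin{lemma}\label{l:lin}
Modulo negligible errors, $\mathcal L_0$ sends all moderate errors into $\mathcal A+\mathcal B$, and
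\[
\mathcal L_1(\mathcal A+\mathcal B)\subset\mathcal A+\mathcal T,\qquad
\mathcal L_2\mathcal A\subset\mathcal H+\mathcal T,\qquad
\mathcal L_3\mathcal H=0,\qquad \mathcal L_i\mathcal T\subset\mathcal T .
\]
Moreover, the errors in $\mathcal L_4\mathcal T$ have $\dot c=0$.
\end{lemma}

\begin{proof}
A coboundary telescopes along $W_i$ to the coboundary of the fields $\Phi_q^*Y_1$. Identity \eqref{eq:sim} holds for $W_i$ and for all $\e$ and $c$. Differentiating it shows that a variation induces a variation plus a coboundary. For $W_4$, the simulated letters do not depend on $c$. This proves the statements about $\mathcal T$. Proposition~\ref{p:cor} gives $\mathcal L_3\mathcal H=0$.

Next let $e\in\mathcal A$ and $i\in\{1,2\}$, and apply \eqref{eq:dec}. The part $e'$ is cancelled. The terms in $Y$ form a coboundary on the cycle, except that the last step uses $Y(|W_i|+1)$ in place of $Y(1)$. This discrepancy is a global field acting on the output of the last step. Modulo a coboundary, it acts on the input of the first step. So, apart from trivial errors, only a global field $Y_0$ at the first step remains. It induces the errors $\Phi_q^*Y_0$, which form a uniform family. Thus $\mathcal L_i\mathcal A\subset\mathcal H+\mathcal T$.

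Now fix a letter of level $i+1$ and one of its cells. The prefixes of $W_i$ are regular in $(tq,\zeta)$. So any moderate error of level $i$ makes a slowly varying contribution, provided that the cell on which it is evaluated does not depend on $q$. This covers global letters and all hidden phases, including the detour. Only exposed table letters remain.

For $i=0$, the contribution of an exposed letter depends arbitrarily on $q$. At that moment, the encoded point has been obtained from $\xi$ by fixed global words and, possibly, by $a_q$ or a half shear. So the contribution lies in $\mathcal B$.

For $i=1$, let the error belong to $\mathcal B$. By Proposition~\ref{p:cor}(4), exposed letters are applied only on the cells $q+bL$ and $\pi_1(q)$. The permutations that they use move between these cells, and the values of $\chi_1$ that they use are determined by $a_q$. Since $\pi_1(q)=q+1$, the contribution is slowly varying. The only exception is the last step of the cycle of level $2$, where $\pi_1(q)\neq q+1$. The discrepancy there arises after all blocks have been executed, so it is a global field acting on the output of that step. As above, it moves to the first step modulo a coboundary. Hence $\mathcal L_1\mathcal B\subset\mathcal A+\mathcal T$.
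\end{proof}

\subsection{Renormalization}

\begin{prop}\label{p:ren}
Let $\e$ be small, and let a machine of type $\alpha$ be perturbed with $\|e\|\le t^r$. Then there are $\tilde\e=\e'(1+O(t^{r-C}))$ and coordinate changes on the states of level $5$, $O(t^{r-C})$-close to the identity in $C^r$, with the following property. In these coordinates, the steps induced on level $5$ form a machine of type $\alpha+1$ with parameter $\tilde\e$, perturbed with $\|\tilde e\|\le\tilde t^{\,r}$.
\end{prop}

\begin{proof}
Put $\eta=t^r$. Fix a step of level $5$ and one of its cells, enlarged by a constant factor. Its unperturbed execution is an admissible word of level $0$.

Let $e^0$ consist of the Taylor polynomials of $e$, of degree $r-1$, at the centers of the cells. Admissible words stay within $O(t)$ of these centers in normalized coordinates. There $e-e^0$ has $C^r$ norm $O(t^{r-1}\eta)$ in working coordinates. The execution of a long step on the segment cell $u$ uses only the segment cell $G(u)$ of level $0$, so overlapping cells cause no ambiguity.

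For a prefix $\varphi$, write $\varphi^{-1}\circ(\id+e)\circ\varphi=\id+b$. Then $\varphi(\zeta+b)=\varphi+e\circ\varphi$. Since $\varphi$ is regular and $(D\varphi)^{-1}$ is moderate, the contraction principle in $C^r$ gives
\[
b=\varphi^*e^0+O\bigl(t^{r-C}\eta+t^{-C}\eta^2\bigr).
\]
The first term is $O(t^{-C}\eta)$ in $C^{r+1}$. So we may compose these finitely many maps without losing derivatives. The error of the level $5$ step is
\[
\mathcal L_4\mathcal L_3\mathcal L_2\mathcal L_1\mathcal L_0\,e^0+O(t^{2r-C})\quad\text{in }C^r .
\]

Apply Lemma~\ref{l:lin} to the monomials of $e^0$. The first term is a coboundary, plus a variation of $\e'$, plus $O(t^{r-C}\eta)$. The coboundary and the variation have size $O(t^{-C}\eta)$. They do not depend on the errors on segment cells, since those cells are used only to simulate long steps.

Change the coordinates and the parameter accordingly. This removes both terms, up to $O(t^{-C}\eta^2)$. So $\|\tilde e\|=O(t^{2r-C})$. As $\tilde t\ge\frac12t^{3/2}$ and $r$ is large compared with $C$, this is at most $\tilde t^{\,r}$.
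\end{proof}

We shall need one more consequence. Use the coordinates $(u,y/\varrho)$ for the point $(1+\ell u,y)$ of a long step. Consider the map from the starting point of a long step of level $5$ to the starting point of any long step of level $0$ inside it. By Section~\ref{ss:wait}, \eqref{eq:hid} and \eqref{eq:det},
\begin{equation}\label{eq:contr}
\text{this map is $O(t)$-close in $C^1$ to }(u,v)\mapsto(G(u),0).
\end{equation}
The perturbation and the coordinate changes add only $O(t^{r-C})$.

\section{Proof of Theorem~\ref{A} and Theorem~\ref{B}}\label{s:proof}

\subsection{Non-orientable surfaces}
Fix a small $\e$. Place the states of the machine of type $0$ as disjoint discs in a connected component of the surface. Its steps, on slightly enlarged cells, define an embedding of a finite disjoint union of closed discs. In a connected non-orientable surface, any two such embeddings are ambient isotopic \cite[Chapter 8]{Hi}. So the steps extend to a $C^\infty$ diffeomorphism $f_0$.

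Every $f$ that is $C^r$-close to $f_0$ defines a perturbed machine with $\|e\|\le t^r$. Iterating Proposition~\ref{p:ren} gives a perturbed machine for each \emph{generation} $l\ge0$. Each of its steps is an orbit segment of $f$.

\smallskip
\emph{Durations.} Let $d_l$ and $d_l^*$ be the durations of the ordinary and long steps of generation $l$. By the choice of $m_*$,
\[
d_{l+1}\le\tfrac12m_*d_l,\qquad d^*_{l+1}=A_ld_l^*+O(d_l),
\]
where $A_l\ge m_*$ counts the long steps of generation $l$ inside one of generation $l+1$. Hence
\begin{equation}\label{eq:dur}
d_l\le2^{-l}d^*_l,\qquad d_l^*=O(A_0\cdots A_{l-1}).
\end{equation}

\smallskip
\emph{The open set.} Let $U$ be the set of points $(2,0)+\lambda(u,v)$, $(u,v)\in\operatorname{int}\Pi$, in the first state of the side chain of generation $0$. The orbit of such a point runs through the side chains of generations $0,1,2,\dots$ in turn. Its passage from one side chain to the next, \emph{stage} $l$, consists of one long step and a bounded number of ordinary steps of generation $l$.

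The prefixes of a stage, and their inverses, have derivatives $O(t^{-C})$. So, in the coordinates $(u,v)$, the stage is $O(t^{r-C})$-close in $C^1$ to $f_t$ if its type is $0$, and to the identity otherwise. Grouping the stages by $m_0$ gives maps $g_i$ that satisfy the hypotheses of Proposition~\ref{p:kan}.

Let $U_j\subset U$ be the set of points with $u_i\in I_j$ for all large $i$. It has positive area in every nonempty open subset of $U$. For a point of $U_j$, the long step of every late stage has $u\in I'_j$. By \eqref{eq:contr}, so do all the long steps of earlier generations inside it. Call these steps of \emph{class} $j$.

\smallskip
\emph{Long steps fill the time.} Fix $m$ and a point of $U_j$. Consider a time $\tau$ in stage $l+1$, so that $\tau\ge d_l^*$. For $m\le i\le l$, at most $\tau/d^*_{i+1}+1$ long steps of generation $i+1$ have begun by then. Each of them spends $O(d_i)$ time in ordinary steps of generation $i$. The stages themselves spend $O(d_{l+1})=o(\tau)$ time in ordinary steps.

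By \eqref{eq:dur}, the times not covered by complete long steps of generation $m$ and class $j$ have upper density $O(2^{-m})$. The same estimate holds inside any long step of a later generation.

\smallskip
\emph{Convergence.} Let $\mathcal E_l$ be the set of empirical measures of long steps of generation $l$ and class $j$. Compare two such steps. They contain long steps of generation $m<l$ at the same times and in the same states. By \eqref{eq:contr} and $|G'|\le\frac14$, corresponding starting points are $O(2^{-(l-m)})$ apart.

For fixed $m$, the corresponding orbit segments of $f$ therefore become uniformly close as $l\to\infty$. They cover all but a fraction $O(2^{-m})$ of the time. So the diameter of $\mathcal E_l$ tends to $0$ in the weak$^*$ topology.

Every limit of empirical measures of a point of $U_j$ is within $O(2^{-m})$ of the closed convex hull of $\mathcal E_m$, for every $m$. Hence all these limits are one invariant measure $\mu_j$, and $U_j$ is contained in its basin.

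\smallskip
\emph{Ergodicity.} Let $\phi$ be continuous and $\delta>0$. For $m$ large, the average of $\phi$ along every long step of generation $m$ and class $j$ is within $\delta$ of $\int\phi\,d\mu_j$. These steps cover all but density $\delta$ of the orbit of a point of $U_j$. Averaging along this orbit, which is generic for $\mu_j$, gives
\[
\limsup_{\tau\to\infty}\int\Bigl|\frac1\tau\sum_{i<\tau}\phi\circ f^i-\int\phi\,d\mu_j\Bigr|\,d\mu_j=O(\delta).
\]
So $\mu_j$ is ergodic.

\smallskip
\emph{Distinctness.} By \eqref{eq:dur}, long steps of generation $0$ have positive frequency along the orbit of a point of $U_j$. From some time on, they all have $u\in I'_j$. The intervals $I_j'$ are disjoint and compact, so the measures $\mu_1,\dots,\mu_k$ are distinct. This proves Theorem~\ref{A} for surfaces.

\smallskip
For Theorem~\ref{B}, take $k=2$. In each side chain, replace instruction (1) by $(u,v)\mapsto(u_\alpha+tu,v)$. Here $u_\alpha$ is the midpoint of $I_1$ for even $\alpha$ and of $I_2$ for odd $\alpha$. For a slightly smaller $U$, every orbit follows all the stages, and the classes of their long steps alternate.

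Stage $l$ contains $A_0\cdots A_{l-1}$ long steps of generation $0$. As $A_l\ge m_*\ge4$, this is at least three quarters of all those made so far. By \eqref{eq:dur}, it is also a definite fraction of the elapsed time. So the frequencies of the two classes do not converge, and neither do the empirical measures of any point of $U$.

\subsection{Dimension at least three}
Let $d=\dim M\ge3$, and let $f_0$ be the diffeomorphism above on a non-orientable surface $\Sigma$. The total space of the bundle $\det T\Sigma\oplus\mathbb R^{d-3}$ is orientable. Lift $f_0$ to an orientation-preserving map $\hat f_0$ of this space that multiplies the norm in the fibers by a very small constant.

Over the state discs the bundle is trivial. Embed the products of these discs with the unit ball of the fiber disjointly in a coordinate ball of $M$, preserving orientation. Over the enlarged cells, $\hat f_0$ is then an orientation-preserving embedding of finitely many disjoint closed balls. It extends to a diffeomorphism $f_1$ of $M$ \cite[Chapter 8]{Hi}.

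Let $f$ be $C^r$-close to $f_1$. A cutoff gives a map $\hat f$ that is $C^r$-close to $\hat f_0$ and agrees with $f$ over the cells, near the zero section. The zero section is $r$-normally attracting. By \cite{HPS}, $\hat f$ has an invariant surface $C^r$-close to it, and the induced map on that surface is $C^r$-close to $f_0$. Since the contraction is very strong, a neighbourhood of the surface is fibered by strong stable discs, with a $C^1$ projection.

The orbits of $U$ stay in a compact subset of the interior of the cells. So the orbits in short strong stable discs through $U$ are orbits of $f$, and they have the same statistics as their base points. The union of these discs is an open subset of $M$. Its projection onto $U$ is a $C^1$ submersion, so the preimage of each $U_j$ has positive volume in every nonempty open subset of it. This proves both theorems. \qed

\begin{thebibliography}{99}

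\bibitem{AYYK} J.~C. Alexander, J.~A. Yorke, Z.~You and I.~Kan, Riddled basins, \emph{Internat. J. Bifur. Chaos} 2 (1992), 795--813.

\bibitem{Ar} V.~Ara\'ujo, Attractors and time averages for random maps, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 17 (2000), 307--369.

\bibitem{BB} P.~Berger and S.~Biebler, Emergence of wandering stable components, \emph{J. Amer. Math. Soc.} 36 (2023), 397--482.

\bibitem{BP} C.~Bonatti and R.~Potrie, Many intermingled basins in dimension 3, \emph{Israel J. Math.} 224 (2018), 293--314.

\bibitem{CV} E.~Colli and E.~Vargas, Non-trivial wandering domains and homoclinic bifurcations, \emph{Ergodic Theory Dynam. Systems} 21 (2001), 1657--1681.

\bibitem{DVY} D.~Dolgopyat, M.~Viana and J.~Yang, Geometric and measure-theoretical structures of maps with mostly contracting center, \emph{Comm. Math. Phys.} 341 (2016), 991--1014.

\bibitem{DRS} B.~Durand, A.~Romashchenko and A.~Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.} 78 (2012), 731--764.

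\bibitem{FHS} A.~Fakhari, A.~J. Homburg and S.~van Strien, Intermingled basins: Kan's example on the Riemann sphere, arXiv:2606.04783.

\bibitem{Fa} B.~Fayad, Topologically mixing flows with pure point spectrum, in \emph{Dynamical systems, Part II}, Scuola Norm. Sup., Pisa, 2003, 113--136.

\bibitem{Ga} P.~G\'acs, Reliable cellular automata with self-organization, \emph{J. Statist. Phys.} 103 (2001), 45--267.

\bibitem{GORY} C.~Grebogi, E.~Ott, F.~Romeiras and J.~A. Yorke, Critical exponents for crisis-induced intermittency, \emph{Phys. Rev. A} 36 (1987), 5365--5380.

\bibitem{Hi} M.~Hirsch, \emph{Differential topology}, Springer, 1976.

\bibitem{HPS} M.~Hirsch, C.~Pugh and M.~Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem{IKS} Y.~Ilyashenko, V.~Kleptsyn and P.~Saltykov, Openness of the set of boundary preserving maps of an annulus with intermingled attracting basins, \emph{J. Fixed Point Theory Appl.} 3 (2008), 449--463.

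\bibitem{Kan} I.~Kan, Open sets of diffeomorphisms having two attractors, each with an everywhere dense basin, \emph{Bull. Amer. Math. Soc.} 31 (1994), 68--74.

\bibitem{KLV} K.~Khodjasteh, D.~Lidar and L.~Viola, Arbitrarily accurate dynamical control in open quantum systems, \emph{Phys. Rev. Lett.} 104 (2010), 090501.

\bibitem{KS} S.~Kiriki and T.~Soma, Takens' last problem and existence of non-trivial wandering domains, \emph{Adv. Math.} 306 (2017), 524--588.

\bibitem{MW} I.~Melbourne and A.~Windsor, A $C^\infty$ diffeomorphism with infinitely many intermingled basins, \emph{Ergodic Theory Dynam. Systems} 25 (2005), 1951--1959.

\bibitem{Mo} C.~Moore, Generalized shifts: unpredictability and undecidability in dynamical systems, \emph{Nonlinearity} 4 (1991), 199--230.

\bibitem{Pa} J.~Palis, A global view of dynamics and a conjecture on the denseness of finitude of attractors, \emph{Ast\'erisque} 261 (2000), 335--347.

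\bibitem{Ta} F.~Takens, Orbits with historic behaviour, or non-existence of averages, \emph{Nonlinearity} 21 (2008), T33--T36.

\bibitem{Tu} D.~Turaev, Maps close to identity and universal maps in the Newhouse domain, \emph{Comm. Math. Phys.} 335 (2015), 1235--1277.

\bibitem{UV} R.~Ures and C.~H. V\'asquez, On the non-robustness of intermingled basins, \emph{Ergodic Theory Dynam. Systems} 38 (2018), 384--400.

\bibitem{Wr} E.~M. Wright, Prouhet's 1851 solution of the Tarry--Escott problem of 1910, \emph{Amer. Math. Monthly} 66 (1959), 199--201.

\end{thebibliography}

\end{document}
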